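\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\II}{\mathbb{I}}
\newcommand{\JJ}{\mathbb{J}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\LL}{\Lambda}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fZ}{\mathfrak{Z}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cA}{\mathcal{A}}
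\newcommand{\cP}{\mathcal{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sw}{\mathsf{w}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cyc}{\mathrm{cyc}}
\newcommand{\ac}{\mathrm{ac}}
\newcommand{\BF}{\mathrm{BF}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Char}{char}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Anticyclotomic main conjectures for ring class twists]{Anticyclotomic $p$-ordinary main conjectures for ring class twists of elliptic modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

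\begin{abstract}
Let $f$ be a $p$-ordinary newform of even weight without complex multiplication, and let $K$ be an imaginary quadratic field in which $p$ splits. We prove, after inverting $p$, the anticyclotomic main conjecture for the twists of $f$ by ring class characters, in both the \emph{definite} and the \emph{indefinite} case. Apart from coprimality of conductors, nothing is assumed about the level, the character or the residual representation.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $p\geq5$ be a prime, and let $K$ be an imaginary quadratic field of discriminant $-D_K$ in which $p$ splits as $\fp\fp^c$. We write $\eta$ for the quadratic character of $K$. The Galois group of the $\ZZ_p^2$-extension $K_\infty/K$ decomposes as $\Gamma=\Gamma^\cyc\times\Gamma^\ac$, where $\Gamma^\ac$ is the group of the anticyclotomic extension $D_\infty/K$. Let $L/\QQ_p$ be a sufficiently large finite extension with ring of integers $\fo$, and let $\LL$, $\LL_\cyc$, $\LL_\ac$ be the Iwasawa algebras of these groups over $\fo$. Put $S=\gamma_\cyc-1$, where $\gamma_\cyc\in\Gamma^\cyc$ has cyclotomic character $1+p$.

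Let $f\in S_k(\Gamma_0(N))$ be a $p$-ordinary newform of even weight $k\geq 2$ without complex multiplication. Let $V_f$ be the self-dual twist of its Galois representation and $T_f$ any stable lattice. Let $\alpha$ be a ring class character of finite order, and let $\ff$ be the prime-to-$p$ part of its conductor. \emph{We assume throughout that $N$ is prime to $p\ff D_K$.} The root number of $f/K\otimes\alpha$ is then $\epsilon(f/K)=-\eta(N)$. We expand the two-variable $p$-adic $L$-function of Hida and Perrin-Riou, an element of $\LL\otimes L$, as
\[
\fL_f^{(\alpha)}\equiv\fL_{f,0}^{(\alpha)}+\fL_{f,1}^{(\alpha)}\frac{S}{\log_p(1+p)}\pmod{S^2},\qquad \fL_{f,j}^{(\alpha)}\in\LL_\ac\otimes L .
\]
As in \cite{BL18}, $\fX(f\otimes\alpha/D_\infty)$ and $\fX(f\otimes\alpha/K_\infty)$ are the duals of the Greenberg Selmer groups, and $\mathfrak{Reg}_\ac$ is the characteristic ideal of the cokernel of the $\LL_\ac$-adic height pairing. The characteristic ideal of a non-torsion module is zero.

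The anticyclotomic main conjecture for non-CM forms was first studied for trivial $\alpha$, by Bertolini--Darmon \cite{BD05} and Chida--Hsieh \cite{CH} when $\epsilon(f/K)=+1$ (the definite case) and by Howard \cite{Ho} when $\epsilon(f/K)=-1$ (the indefinite case). For trivial $\alpha$, equalities are now known in many situations, each under conditions on the weight or on the residual representation; see \cite{SU,BCS,YZ,CGS,LPV}.

Less is known for general $\alpha$. B\"uy\"ukboduk and Lei \cite[Theorem~1.1]{BL18} bound the Selmer group from above in both cases. They assume that the Galois image is big, that $\alpha(\fp)\ne\alpha(\fp^c)$, that the ray class number modulo $\ff$ is prime to $p$, that there is no exceptional zero modulo $p$, and that the inert part $N^-$ of $N$ is square-free. For the opposite bound they appeal to Skinner--Urban \cite{SU}, whose main theorem is formulated for the trivial tame character, and to Wan \cite{Wan}. In the indefinite case their equality requires in addition that $N$ be square-free, that $k\equiv2\bmod (p-1)$ with a $p$-old form in weight two, and that $\bar\rho_f$ ramify at a prime dividing $N^-$. The sequel \cite{BL22} weakens the conditions on $\alpha$ for the upper bound, keeping the big image hypothesis. Wan's method is developed further in weight two in \cite{CLW}.

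We remove all of these hypotheses.

\begin{theorem}\label{thm:main}
Let $f$ and $\alpha$ be as above.

\smallskip\noindent\textup{\textbf{(i)}} If $\epsilon(f/K)=+1$, then $\fX(f\otimes\alpha/D_\infty)$ is $\LL_\ac$-torsion, and
\[
\Char\bigl(\fX(f\otimes\alpha/D_\infty)\bigr)\otimes L=\bigl(\fL_{f,0}^{(\alpha)}\bigr).
\]
\textup{\textbf{(ii)}} If $\epsilon(f/K)=-1$, then $\fL_{f,0}^{(\alpha)}=0$, the module $\fX(f\otimes\alpha/D_\infty)$ has rank one, and
\[
\mathfrak{Reg}_\ac\cdot\Char\bigl(\fX(f\otimes\alpha/D_\infty)_{\mathrm{tor}}\bigr)\otimes L=\bigl(\fL_{f,1}^{(\alpha)}\bigr).
\]
\end{theorem}

In particular, $\bar\rho_f$ may be reducible, $\alpha$ may have any order, $p$ may divide the class number, and all primes dividing $N$ may split in $K$. Theorem~\ref{thm:main} follows by descent from a statement in two variables.

\begin{theorem}\label{thm:two}
There is $h\in\LL_\cyc\otimes L$, not divisible by $S$, such that
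\[
h\cdot\Char\bigl(\fX(f\otimes\alpha/K_\infty)\bigr)\otimes L=\bigl(\fL_f^{(\alpha)}\bigr).
\]
\end{theorem}

\begin{remark}
Three expected refinements are not proved here. As in \cite{BL18}, we do not determine the power of $p$. We do not show that $h$ is a unit. Finally, we do not show that $\mathfrak{Reg}_\ac\neq0$, although Theorem~\ref{thm:main}(ii) makes this equivalent to $\fL_{f,1}^{(\alpha)}\ne0$.
\end{remark}

The lower bound on the Selmer group comes from Eisenstein congruences on $\mathrm{GU}(2,2)$. This strategy, the Hida theory it needs, and the idea of testing Fourier coefficients against a CM family are due to Skinner and Urban. We do not construct the Eisenstein family by pullback. Instead we normalise it by its constant term, and show through a Bessel period that it has poles at the zeros of the $p$-adic $L$-function. (Xu \cite{Xu1} studies related periods of Klingen Eisenstein series with a similar aim.) The functional equation lets us avoid the zeros of the auxiliary factors, so no non-vanishing result modulo $p$ is needed.

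The upper bound uses the Beilinson--Flach classes of \cite{KLZ}. In place of Kolyvagin derivatives we use auxiliary primes with invertible Euler factor, and control their Bockstein maps by commutators. We take this technique from Xu \cite{Xu2}, who applies it at the prime above $p$ of the cyclotomic Iwasawa algebra and attributes it to OpenAI and to Fan and Wan. We adapt it to two variables, to local conditions at $p$, and to the self-dual line.

\subsection*{Notation and hypothesis}
The only hypotheses are those stated above. We write $\fL=\fL_f^{(\alpha)}$. Fix an isomorphism $\CC\cong\CC_p$ inducing $\fp$; the symbol $O(\cdot)$ refers to the $p$-adic absolute value. Frobenius elements and class field theory are normalised geometrically, and $\eps$ is the cyclotomic character. We write $L(M)$ for the value at $0$ of the $L$-function of $M$, so that $L(V_f\otimes\chi(s))=L(f/K,\chi,k/2+s)$. A superscript $\Sigma$ removes the Euler factors at a finite set $\Sigma$ of primes different from $p$.

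A character of $G_K$ has \emph{type} $(r_\fp,r_{\fp^c})$ if it equals $\eps^{r_\fq}$ on the inertia group $I_\fq$ for both $\fq\mid p$. The principal units at $\fp$ embed as an open subgroup of $\Gamma^\ac$. We may therefore fix a character $\xi$ of $\Gamma^\ac$ of type $(p-1,1-p)$, and a twist $\chi_0$ of $\alpha$ by a character of $\Gamma^\ac$ which has some type $(l_0,-l_0)$. As a Hecke character, $\xi$ is unramified, and it is trivial on $K_q^\times$ for every non-split prime $q$.

Let $\mathbf f$ be the Hida family through $f$, with normal coefficient ring $\II$, and let $\wp\subset\II$ be the prime of $f$. Since $\II$ is \'etale over weight space at $\wp$, there is $n_0$ such that the family contains newforms $f_\kappa\in S_\kappa(\Gamma_0(N))$ with coefficients in $\fo$, depending $p$-adically continuously on $\kappa\in k+2(p-1)p^{n_0}\ZZ_{\ge0}$. We only use these weights. Let $\mathbf V$ be the self-dual representation over $\II_\wp$, with specialisations $V_\kappa$ and ordinary filtration $F^\pm$. Put
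\[
R=\II[[\Gamma]],\qquad A=\II[[\Gamma^\cyc]],
\]
and let $\Psi\colon G_K\to\LL^\times$ be $\alpha$ times the tautological character.

\section{The analytic theory}

\subsection{Root numbers and non-vanishing}
We use the theorems of Tunnell--Saito and Waldspurger in the form of \cite[Theorems~1.3 and~1.4]{YZZ}. The next result is known under additional hypotheses (see \cite[\S2.3]{BL18}). We prove it by the method of Cornut and Vatsal \cite{CV}, applied at the archimedean place in case (ii).

\begin{proposition}\label{prop:nv}
\textup{(i)} If $\epsilon(f/K)=+1$, then $L(V_f\otimes\chi)\ne0$ for some twist $\chi$ of $\alpha$ by a finite order character of $\Gamma^\ac$.

\textup{(ii)} If $\epsilon(f/K)=-1$, then for either choice of sign there is $\chi\in\chi_0\xi^\ZZ$ of type $(l,-l)$ with $\pm l\ge k/2$ and $L(V_f\otimes\chi)\neq0$.
\end{proposition}

\begin{proof}
In case (i), put $v=p$ and $\chi_*=\alpha$, and let $\Xi$ be the group of finite order characters of $\Gamma^\ac$. In case (ii), put $v=\infty$, $\chi_*=\chi_0$ and $\Xi=\xi^\ZZ$. Let $\sT$ be the torus $K^\times/\QQ^\times$, let $\Delta\subset\sT(\QQ)\backslash\sT(\A)$ be the common kernel of $\Xi$, and let $\sT_0$ be the maximal compact subgroup of $\sT(\A^v)$. An ideal killed by $\xi$ is stable under conjugation, as one sees by passing to a principal power. Hence $\Delta\cap\sT(\A^v)=\sT_0$. This group has finite index in $\Delta$, and the $v$-components of coset representatives $t_1=1,\dots,t_n$ are distinct modulo $\sT(\QQ)$.

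By Tunnell--Saito and the value of the root number, there is a quaternion algebra $B\supset K$, split at $v$, such that the transfer $\Pi$ of $f$ to $B^\times$ has a vector $\varphi\ne0$ on which $\sT_0$ acts by $\chi_*^{-1}$. In case (ii) we take $\varphi$ holomorphic or antiholomorphic, according to the desired sign of $l$. Suppose that the proposition fails. By Waldspurger, every $B^1(\QQ_v)$-translate of $\varphi$ then has zero toric period against all characters in $\chi_*\Xi$. Fourier inversion gives
\[
\sum_i\chi_*(t_i)\,\varphi\bigl((t_igt_i^{-1})t_i\bigr)=0\qquad\text{for all }g\in B^1(\QQ_v).
\]

The group $H=\{(t_igt_i^{-1})_i\}$ is generated by unipotent one-parameter subgroups. Fix any level away from $v$ and $\infty$. By Ratner's theorem in the arithmetic form of \cite[Theorem~1]{To}, the closure of the image of $H$ in $(B^1(\QQ)\backslash B^1(\A))^n$ at that level is the orbit of a group containing $H$ and of finite index in the $\{v,\infty\}$-adic points of a connected $\QQ$-subgroup of $(B^1)^n$. If this subgroup were proper, then by Goursat's lemma its image in two of the factors would be the graph of a $\QQ$-automorphism of $B^1$. Some $t_i/t_j$ would then be rational at $v$, which is false. So $H$ has dense image.

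It follows that $\varphi$ is constant on $B^1(\A)$, and hence zero there. The same applies to the $\sT(\A)$-translates of $\varphi$. Thus $\varphi$ vanishes on $B^\times B^1(\A)\A_K^\times=\ker(\eta\circ\mathrm{Nrd})$. This forces $\Pi\cong\Pi\otimes\eta$, but $f$ is not a CM form.
\end{proof}

The interpolation formula \cite[Theorem~2.1]{BL18} now gives the following.

\begin{corollary}\label{cor:nv}
We have $\fL_{f,0}^{(\alpha)}\neq0$ if and only if $\epsilon(f/K)=+1$.
\end{corollary}

\subsection{The $p$-adic $L$-function of Hida and Perrin-Riou}
Let $\psi$ have type $(r_\fp,r_{\fp^c})$ with $|r_\fq|<\kappa/2$. Write $\rho_\kappa$ for the unit root of $f_\kappa$ at $p$ and $u_\fq=(\psi\eps^{-r_\fq})(\Frob_\fq)$. Put
\begin{align*}
L^\Sigma_*(\kappa,\psi)&=\frac{\Gamma(\kappa/2+r_\fp)\,\Gamma(\kappa/2+r_{\fp^c})\,L^\Sigma(V_\kappa\otimes\psi)}{\pi^{\kappa+r_\fp+r_{\fp^c}}\langle f_\kappa,f_\kappa\rangle},\\
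\mathcal E(\kappa,\psi)&=\frac{\prod_{\fq\mid p}(1-p^{\kappa/2-1+r_\fq}u_\fq^{-1}\rho_\kappa^{-1})(1-p^{\kappa/2-1-r_\fq}u_\fq\rho_\kappa^{-1})}{(1-p^{\kappa-2}\rho_\kappa^{-2})(1-p^{\kappa-1}\rho_\kappa^{-2})}.
\end{align*}
Comparing complex absolute values shows that $\mathcal E(\kappa,\psi)\ne0$ if $r_\fp+r_{\fp^c}\ne\pm1$.

\begin{theorem}[Hida \cite{Hi88}; see also {\cite[\S2.7]{KLZ}, \cite[\S2.2]{BL18}}]\label{thm:hida}
Let $\psi_0$ have a type, and let $\Sigma$ contain the primes $q\ne p$ at which $f$, $K$ or $\psi_0$ ramifies. The numbers $\mathcal E(\kappa,\psi)L_*^\Sigma(\kappa,\psi)$, for $\psi\in\psi_0\xi^\ZZ\eps^{(p-1)\ZZ}$ in the above range, are interpolated by an element of $R\otimes_\II\II_\wp$.
\end{theorem}

For $\psi_0=\chi_0$ the tame levels in the Rankin--Selberg product are coprime, so any $\Sigma$ is allowed. We denote the resulting element by $\cL^\Sigma$, or by $\cL$ if $\Sigma$ is empty, and $(\kappa,\psi)$ is the point where $\Psi$ specialises to $\psi$. By construction $\cL\bmod\wp$ is $\fL$, up to a unit of $\LL\otimes L$.

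At a point $(\kappa,\chi(s))$ with $\chi\in\chi_0\xi^\ZZ$ of type $(l,-l)$ and $(p-1)\mid s$, put
\[
a=\kappa/2-1-s-l,\qquad b=\kappa/2-1-s+l,\qquad w=2s+2,\qquad c=\kappa-2s.
\]
Thus $\kappa=a+b+w$ and $c=a+b+2$. If $e$ is an integral affine combination of $\kappa/2$, $s$ and $l$, the characters $x\mapsto x^e$ of $\ZZ_p^\times$ are interpolated by an $R$-valued character, for which we use the same notation. We say that $e$ is \emph{constant} on a height one prime $\fZ\not\ni p$ if $(1+p)^e\bmod\fZ$ is algebraic over $L$. For dimension reasons, two combinations with independent linear parts cannot both be constant on $\fZ$. Let $*$ be the involution of $R$ which inverts $\gamma_\cyc$, so that it sends $s$ to $-s$.

\begin{lemma}\label{lem:fe}
\textup{(i)} $\cL^*$ is a unit multiple of $\cL$.

\textup{(ii)} If $x^a$ or $x^b$ is the trivial character modulo $\fZ$, then $\ord_\fZ\cL=0$.
\end{lemma}

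\begin{proof}
The factor $\mathcal E(\kappa,\chi(s))$ is even in $s$. The sign and the conductor of $V_\kappa\otimes\chi$ do not depend on the point, and the conductor is prime to $p$. So (i) follows from the complex functional equation.

If $x^a$ is trivial modulo $\fZ$, then $\fZ$ is generated by the prime element $(1+p)^a-1$, and $p-1$ divides $\kappa/2-1-l$. Take $l>0$, $\kappa$ large and $s=\kappa/2-1-l$. This point lies on $\fZ$, and the value of $\cL$ there is a non-zero multiple of an absolutely convergent Euler product. For $x^b$, argue in the same way with $l<0$.
\end{proof}

\subsection{An auxiliary CM Hida family}
Call a Hecke character $\lambda$ \emph{self-dual} if its restriction to $\A^\times$ is $\eta|\cdot|$. If it has type $(c/2,1-c/2)$, its theta series $g_\lambda$ is a $p$-ordinary newform of weight $c$ and trivial character.

\begin{theorem}[Katz, Finis \cite{Fi}; see {\cite[Theorem~A]{Hs}}]\label{thm:katz}
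Let $\lambda$ be self-dual of type $(n+1,-n)$, $n\ge0$, with root number $+1$. There is a non-zero measure $\mathcal K$ on $\Gamma^\ac$, with values in a discrete valuation ring, such that for $j>0$ and $n_j=n+j(p-1)$,
\[
\mathcal K(\xi^j)=\Omega^{n_j}\,n_j!\,L(\lambda\xi^j)\,(1+O(p^{n_j})).
\]
Here $\Omega\in\CC_p^\times$ depends only on $K$.
\end{theorem}

\begin{lemma}\label{lem:lambda}
There is a self-dual $\lambda_0$ of type $(c_0/2,1-c_0/2)$, with conductor divisible only by non-split primes, such that $c_0\equiv k\bmod 2(p-1)$, $c_0>2|l_0|$, and both $\lambda_0\chi_0^{\pm1}$ have root number $+1$.
\end{lemma}

\begin{proof}
Choose $\lambda_0$ with all the properties but the last, and very ramified at the non-split primes dividing $\ff$. Compute local root numbers with an additive character trivial on $\A$. For a self-dual character they are signs at non-split places and have product $1$ over each split prime. At infinity they depend only on the sign of the weight. At an inert prime they are a fixed sign times $(-1)^e$, where $e$ is the conductor exponent (see \cite{GGP}).

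At a non-split $q\mid\ff$, Deligne's formula for ramified twists says that twisting $\lambda_0$ by $\chi_0^{\pm1}$ multiplies the local root number by $\chi_0(y)^{\pm1}$, for some $y\in K_q^\times$. This is a sign, so the two factors agree. At the other non-split primes $\chi_0$ is quadratic. So $\lambda_0\chi_0^{\pm1}$ have the same root number. If it is $-1$, twist $\lambda_0$ by a ring class character of $5$-power order whose conductor is a new prime $q\equiv-1\bmod 5D_K$. This changes the sign at $q$ only.
\end{proof}

Let $\JJ$ be a second copy of $\LL_\ac$, parametrising the twists $\lambda$ of $\lambda_0$, and put $R'=\II[[\Gamma^\ac]]\widehat\otimes\JJ$. Requiring $\lambda$ to have type $(c/2,1-c/2)$ with $c=\kappa-2s$ makes $R'$ a finite flat $R$-algebra, and $\II\widehat\otimes\JJ$ a finite $A$-algebra.

A \emph{classical point} is a triple $y=(\kappa,\chi,\lambda)$ with $\chi\in\chi_0\xi^\ZZ$, $\lambda\in\lambda_0\xi^\ZZ$ and $a,b,s\geq4$. The closure of the classical points is a copy of $\ZZ_p^3$ in $\Hom(R',\fo)$, every non-empty open subset of which is Zariski dense. A sequence of classical points is \emph{deep} if it converges in $\ZZ_p^3$ while $a,b,s\to\infty$. Every point of $\ZZ_p^3$ is the limit of a deep sequence.

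For a positive integer $t$ prime to $p$, consider the definite quaternion algebra
\[
\sD=\left\{\begin{pmatrix}z&z'\\-t\bar z'&\bar z\end{pmatrix}:z,z'\in K\right\},
\]
which contains $K$ as $z\mapsto\diag(z,\bar z)$. It acts on row vectors $x=(x_1,x_2)$, and $\sD_q=M_2(\QQ_q)$ at split primes. A form $\phi$ of weight $c$ assigns equivariantly to each $h\in\sD^\times(\A_f)$ a linear form $\phi(h)$ on homogeneous polynomials of degree $c-2$ in $x$. Its toric period is
\[
\cP_\chi(\phi)=\int_{K^\times\backslash\A_{K,f}^\times}\chi(\bar z)\,\phi(z)[x_1^bx_2^a]\,dz .
\]
In a Hida family $\boldsymbol\phi$ over $\JJ$, each $\boldsymbol\phi(h)$ with $h\in\sD^\times(\A_f^p)$ is a $\JJ$-valued measure on the primitive vectors of $\ZZ_p^2$. Integrating polynomials of degree $c-2$ gives its specialisations $\phi_\lambda$, which are spherical at $p$ (see \cite[\S2]{BD07}).

\begin{proposition}\label{prop:theta}
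There are an integer $t$, a Hida family $\boldsymbol\phi$ on $\sD^\times$ with the Hecke eigenvalues of the forms $g_\lambda$, and a non-zero $\Theta\in R'$, with the following properties.
\begin{itemize}
\item[(i)] $\cP_\chi(\phi_\lambda)=\Theta(y)(1+O(p^{\min(a,b)}))$ at every classical point $y$.
\item[(ii)] If a height one prime $\fZ\not\ni p$ of $R'$ contains $\Theta$, then $a$, $b$ or $c$ is constant on $\fZ$.
\end{itemize}
\end{proposition}

\begin{proof}
The central value of $g_\lambda/K\otimes\chi$ is $L(\lambda\chi)L(\lambda\chi^{-1})$, and the root number is $+1$. The local components at non-split primes do not depend on $y$, and $|l|<c/2$. So Tunnell--Saito selects a single definite quaternion algebra containing $K$. It is $\sD$ for some $t$, which can be taken prime to $p$ since $p$ splits.

In the transfer of $g_\lambda$ to $\sD^\times$ consider the following line. At a non-split prime $q$, take the $\chi_q$-eigenline of $K_q^\times$. At a split prime $q$ with $q^e\,\|\,\ff$, take the translate of the spherical line by $\left(\begin{smallmatrix}1&q^{-e}\\0&1\end{smallmatrix}\right)$. These lines are cut out by linear conditions on ordinary forms of a fixed level. By Hida's control theorem there is a $U_p$-eigenfamily $\boldsymbol\phi$ such that $\phi_\lambda$ spans the line for almost all $\lambda$. Define $\boldsymbol\phi'$ in the same way for $\chi^{-1}$.

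Define $\Theta$ by the formula for $\cP_\chi$, integrating $x_1^bx_2^a$ only over $(\ZZ_p^\times)^2$. By the $U_p$-eigenproperty and translation by $\diag(p^n,1)\in K_p^\times$, the region $p^n\ZZ_p^\times\times\ZZ_p^\times$ contributes $\Theta(y)$ times a number of valuation $nb$ to $\cP_\chi(\phi_\lambda)$. The region $\ZZ_p^\times\times p^n\ZZ_p^\times$ behaves likewise, with valuation $na$. This proves (i). Define $\Theta'$ similarly.

In Waldspurger's formula for our vectors, the normalised local factors at finite places do not depend on $\chi\in\chi_0\xi^\ZZ$. This is clear at non-split and at unramified primes. At a split $q\mid\ff$, the character enters only through the product of the Gauss sums of $\chi_q^{\pm1}$. The archimedean factor is the invariant pairing of $x_1^bx_2^a$ with $x_1^ax_2^b$, which is $\pm a!\,b!/(a+b)!$ with a fixed sign. Hence
\[
\cP_\chi(\phi_\lambda)\,\cP_{\chi^{-1}}(\phi'_\lambda)=C(\lambda)\cdot b!\,L(\lambda\chi)\cdot a!\,L(\lambda\chi^{-1}),
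\]
where $C(\lambda)$ is independent of $\chi$ and non-zero for almost all $\lambda$. Let $\mathcal K_\pm$ be the functions of $\lambda\chi^{\pm1}$ given by Theorem~\ref{thm:katz} and Lemma~\ref{lem:lambda}. They are non-zero, so $\Theta\Theta'\ne0$. Comparing two deep sequences with the same $\lambda$ shows that $\Theta\Theta'/\mathcal K_+\mathcal K_-$ depends only on $\lambda$. Thus $\Theta\Theta'$ is a product of functions of $\lambda$, of $\lambda\chi$ and of $\lambda\chi^{-1}$, each with finitely many zeros. The weights of these three characters are given by $c$, $b$ and $a$, which proves (ii).
\end{proof}

From now on, $\Sigma$ contains the primes dividing $2tN\ff D_K$ and the conductor of $\lambda_0$.

\subsection{Klingen Eisenstein series and their Bessel periods}
Let $G=\mathrm{GU}(2,2)$, with similitude character $\nu$, act on $\mathcal H=\{Z\in M_2(\CC):i({}^t\bar Z-Z)>0\}$. If $\gamma$ has lower blocks $(C,D)$, put $\mu_1=\bar C\,{}^tZ+\bar D$ and $\mu_2=CZ+D$. At a classical point $y$, define an automorphy factor on polynomials $v(x,x')$ of bidegree $(a,b)$ in two row vectors by
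\[
(J(\gamma,Z)v)(x,x')=\nu(\gamma)^{-(\kappa+w)/2}(\det\mu_1)^{w/2+l}(\det\mu_2)^{w/2-l}\,v(x\mu_1,x'\mu_2).
\]
A form of weight $y$ and level $U$ is a holomorphic function $F$ on $\mathcal H\times G(\A_f)/U$, with values in these polynomials, such that $F(\gamma Z,\gamma g)=J(\gamma,Z)F(Z,g)$ for $\gamma\in G(\QQ)^+$. We write $F=\sum_\beta F_\beta(g)e^{2\pi i\tr\beta Z}$. We take $U_q=G(\ZZ_q)$ for $q\notin\Sigma$, and $U_q$ sufficiently small, independently of $y$, for $q\in\Sigma$.

Let $P$ be the Klingen parabolic of matrices $\gamma$ with last row $(0,0,0,d)$. The first and third coordinates give a map $\gamma\mapsto\gamma^\flat$ from $P$ to $\mathrm{PGU}(1,1)=\mathrm{PGL}_2$. Let $\sw$ be $\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ in the second and fourth coordinates. Let $\varphi_y(\tau,g)$ be supported on $g\in P(\A_f)\sw_\Sigma U$, where it is given by
\begin{equation}\label{eq:section}
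\varphi_y(\tau,\gamma\sw_\Sigma u)=\chi(d)\,|\nu(\gamma)/d\bar d|_{\A_f}^{s+1}\,f_\kappa(\tau,\gamma^\flat).
\end{equation}
Here $f_\kappa$ is viewed as an adelic form on $\mathrm{PGL}_2$. With $v_0=x_1^a(x_1')^b$, the Klingen Eisenstein series is
\[
E_y(Z,g)=\sum_{\gamma\in P(\QQ)^+\backslash G(\QQ)^+}\varphi_y((\gamma Z)_{11},\gamma g)\,J(\gamma,Z)^{-1}v_0 .
\]
It converges absolutely since $w>6$, and its image under the Siegel operator $\Phi$ is $\varphi_yv_0$. Its Satake parameters are those of
\begin{equation}\label{eq:eis}
\chi(s)\oplus V_\kappa\oplus\chi(1-s).
\end{equation}

Put $\beta_0=\diag(1,t)$ and $m(h)=\diag(\det h\cdot{}^t\bar h^{-1},h)$ for $h\in\sD^\times$. Then $m(h)$ fixes $\beta_0$, and $\mathsf j=\left(\begin{smallmatrix}0&1\\-t&0\end{smallmatrix}\right)$ satisfies $\mathsf j\bar h=h\mathsf j$. So we can define the Bessel period
\[
\ell_y(F)=\int_{\sD^\times\backslash\sD^\times(\A_f)}\phi_\lambda(h)\bigl[F_{\beta_0}(m(h))(x\mathsf j,x)\bigr]\,dh .
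\]

\begin{proposition}\label{prop:period}
There is a constant $C\ne0$ such that at every classical point
\[
\ell_y(E_y)=C\,(-t)^at^{2s}\,\frac{L_*^\Sigma(\kappa,\lambda(s-1))}{L_*^\Sigma(\kappa,\chi(s))\;\zeta(1-2s)\prod_{q\in\Sigma}(1-q^{-2s})}\,\cP_\chi(\phi_\lambda).
\]
\end{proposition}

\begin{proof}
The Siegel parabolic has two orbits on $P(\QQ)\backslash G(\QQ)$, the set of isotropic lines. The closed orbit contributes only to singular Fourier coefficients. The other is represented by the elements $\sw\,n(X)\,m(h)$, where $h\in K^\times\backslash\sD^\times$ and $n(X)$ is translation by a hermitian matrix $X=\left(\begin{smallmatrix}0&z\\\bar z&r\end{smallmatrix}\right)$. Integration over the upper left entry picks out the coefficient $\varphi_y^{(1)}$ of $e^{2\pi i\tau}$ in $\varphi_y$. The sum over $X$ unfolds to the product of an archimedean and a finite integral.

We compute the archimedean integral at $Z=\diag(\tau,\tau')$. Put $u=\tau'+r$. Then $(\sw(Z+X))_{11}=\tau-|z|^2/u$, and after evaluation at $(x\mathsf j,x)$ the integral is
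\[
\int_{\mathbb R}\int_\CC u^{-w}\Bigl(-tx_2-\frac zux_1\Bigr)^a\Bigl(x_1-\frac{\bar z}ux_2\Bigr)^be^{-2\pi i(|z|^2/u+tu)}\,d^2z\,dr .
\]
Only the monomials $|z|^{2j}$ survive the angular integration. We have
\[
\int_\CC|z|^{2j}e^{-2\pi i|z|^2/u}d^2z=\pi j!\Bigl(\frac u{2\pi i}\Bigr)^{j+1},\qquad
\int_{\mathbb R}u^{-n}e^{-2\pi itu}dr=\frac{(-2\pi i)^nt^{n-1}}{\Gamma(n)} .
\]
So the integral is $-\pi(-t)^a(2\pi it)^{2s}x_1^bx_2^a$ times
\begin{equation}\label{eq:gamma}
\sum_j\binom aj\binom bj\frac{j!}{\Gamma(w-1+j)}=\frac{\Gamma(\kappa-1)}{\Gamma(\kappa/2+s+l)\,\Gamma(\kappa/2+s-l)},
\end{equation}
where the equality is the Chu--Vandermonde identity.

For $z\in\A_{K,f}^\times$, the element $m(z)$ commutes with $\sw$ and acts on $\varphi_y$ by $\chi(\bar z)$. What remains of $\ell_y(E_y)$ is therefore
\[
\int_{\A_{K,f}^\times\backslash\sD^\times(\A_f)}\cP_\chi(h\phi_\lambda)\int\varphi_y^{(1)}(\sw\,n(X)\,m(h))\,\mathbf e_f(-tr)\,dX\,dh,
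\]
with $\mathbf e_f$ the finite part of the standard additive character. By uniqueness of toric functionals this is $\cP_\chi(\phi_\lambda)$ times an Euler product.

At $q\in\Sigma$, the elements $\sw\,n(X)\,m(h)$ parametrise an open subset of $P\backslash G$. If $U_q$ is small, the support condition confines $(X,h)$ to a small neighbourhood of $(0,1)$, on which the integrand is constant. The local factor is a volume independent of $y$.

For $q\notin\Sigma$, restrict to $\{\det=\nu^2\}/\mathbb G_m\cong\mathrm{SO}(4,2)$. There $P$ has Levi factor $\GL_2\times\mathrm{SO}(2)$, the inducing representation is $\Pi_{f_\kappa}|\det|^{s'}\otimes\chi$ with $s'=s-\frac12$, and $\sD^\times/\QQ^\times=\mathrm{SO}(3)$. Our integral is that of Ginzburg, Piatetski-Shapiro and Rallis. By \cite{GPSR} (see also \cite[\S4]{JZ}), its unramified factor is
\[
\frac{L_q(s'+\frac12,\Pi_{f_\kappa}\times\Pi_{g_\lambda})}{L_q(s'+1,\Pi_{f_\kappa}\times\chi)\,L_q(2s'+1,\Pi_{f_\kappa},\wedge^2)}
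=\frac{L_q(V_\kappa\otimes\lambda(s-1))}{L_q(V_\kappa\otimes\chi(s))\,\zeta_q(2s)} .
\]
Finally, $\lambda(s-1)$ has type $(\kappa/2-1,2s-\kappa/2)$, so its Gamma factors are $\Gamma(\kappa-1)\Gamma(2s)$. The proposition follows from \eqref{eq:gamma} and $2\Gamma(2s)\zeta(2s)=(2\pi i)^{2s}\zeta(1-2s)$.
\end{proof}

\subsection{Eisenstein congruences}
The $q$-expansion coefficients of a form $F$ on the Igusa tower are the values $F_\beta(g)(x,x')$, for $g\in G(\A_f^p)$ and primitive $x,x'\in\ZZ_p^2$. Let $\|F\|$ be the supremum of their absolute values. For an $R'$-adic form these values lie in $R'$ and are continuous in $(x,x')$.

We pull back the Hida theory of $G$ along our family of weights. Let $\cM$ be the module of ordinary $R'$-adic forms of tame level $U^p$ which vanish at the zero-dimensional cusps. Let $\cS\subset\cM$ be the cusp forms, and let $\mathcal B$ be the module of ordinary $R'$-adic cusp forms on the boundary curves. We use the spherical Hecke operators of $\GL_4(\QQ_q)$ at the split primes $q\notin\Sigma\cup\{p\}$.

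\begin{theorem}[Hida \cite{Hi02}, Skinner--Urban {\cite[\S\S6.2, 6.3, 7.1]{SU}}]\label{thm:SU}
\textup{(i)} The sequence $0\to\cS\to\cM\xrightarrow{\Phi}\mathcal B\to0$ is an exact sequence of finite free $R'$-modules. At a classical point $y$ it specialises to the corresponding sequence of ordinary $p$-adic forms of weight $y$.

\textup{(ii)} If $s$ is large in terms of $a$ and $b$, then $\cS_y\otimes L$ consists of classical cusp forms. Each eigenform in it has a four-dimensional representation of $G_K$, unramified outside $\Sigma\cup\{p\}$. In the normalisation \eqref{eq:eis}, its restriction to $I_\fp$ is upper triangular with diagonal
\[
(\delta_1,\delta_2,\delta_3,\delta_4)=(\eps^{\kappa/2},\ \eps^{s+l},\ \eps^{1-s+l},\ \eps^{1-\kappa/2}).
\]
The same holds at $\fp^c$, with $-l$ in place of $l$.
\end{theorem}

The Satake parameters of a unitary representation of $\GL_4(\QQ_q)$ have absolute value between $q^{-3/2}$ and $q^{3/2}$. Since $s\ge4$,
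\begin{equation}\label{eq:unitary}
\text{no representation in Theorem~\ref{thm:SU}(ii) has $\chi(s)(\Frob_\fq)$ as an eigenvalue of $\Frob_\fq$,}
\end{equation}
for any prime $\fq$ above a split $q\notin\Sigma\cup\{p\}$. Let $\bh$ be the Hecke algebra of $\cS$ over $R'$. It is reduced, because the points in (ii) are Zariski dense. Let $\theta$ be the $R'$-valued system of eigenvalues which interpolates \eqref{eq:eis}.

\begin{proposition}\label{prop:cong}
Let $\fZ$ be a height one prime of $R'$ with $\fZ\cap A=0$, on which neither $a$ nor $b$ is constant. Let $z$ be a uniformiser of $R'_\fZ$ and $m=\ord_\fZ\cL^\Sigma$. Then $\theta$ induces a homomorphism $\bh\to R'_\fZ/z^m$.
\end{proposition}

\begin{proof}
Replacing $f_\kappa$ by $\mathbf f$ in \eqref{eq:section}, for $\gamma\in P(\A_f^p)$, defines a $\theta$-eigenvector $\mathbf b\in\mathcal B$ with $\mathbf b(y)-\varphi_y=O(p^{\kappa-1})$. Lift it to $\mathbf F\in\cM$. By \eqref{eq:unitary}, $\theta$ does not factor through $\bh$. So some Hecke operator $T$ kills $\cS$ and has $\theta(T)\neq0$. Then
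\[
\mathbf E=\theta(T)^{-1}T\mathbf F\in\cM\otimes\Frac R'
\]
is a $\theta$-eigenvector with $\Phi\mathbf E=\mathbf b$.

We claim that $\|E_y-\mathbf E(y)\|\to0$ along every deep sequence at whose limit $\theta(T)\ne0$. Each normalised minuscule Hecke operator at $p$ is the corresponding $U_p$-operator plus terms belonging to the other Weyl conjugates of its cocharacter. The pairings of our weight with the simple coroots are $a$, $w$ and $b$, so the extra terms have operator norm at most $p^{4-\min(a,b,w)}$. The form $E_y$ is an eigenvector of these Hecke operators with unit eigenvalues, since \eqref{eq:eis} is ordinary. Hence the ordinary projector $e$ satisfies
\[
\|eE_y-E_y\|\le p^{4-\min(a,b,w)}\|E_y\| .
\]
It follows that $\|\Phi(eE_y-\mathbf F(y))\|=o(1)\max(1,\|E_y\|)$. Now $eE_y\in\cM_y\otimes\CC_p$, and $T$ factors through $\Phi\colon\cM\to\mathcal B$. Therefore
\[
|\theta(T)(y)|\cdot\|eE_y-\mathbf E(y)\|=\|T(eE_y-\mathbf F(y))\|=o(1)\max(1,\|E_y\|).
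\]
So $\|E_y\|$ is bounded, and the claim follows.

The formula for $\ell_y$, with $\boldsymbol\phi$ in place of $\phi_\lambda$, defines a linear map $\ell\colon\cM\to R'\otimes L$. The maps $\ell_y$ are bounded for $\|\cdot\|$, uniformly in $y$. We pass to the limit in Proposition~\ref{prop:period} along deep sequences. The factor $\mathcal E(\kappa,\chi(s))$ tends to $1$. So does every factor of $\mathcal E(\kappa,\lambda(s-1))$ except $1-u_\fp\rho_\kappa^{-1}$, which is interpolated by a non-zero element of $\II\widehat\otimes\JJ$. Using Theorem~\ref{thm:hida}, Proposition~\ref{prop:theta}(i) and the Kubota--Leopoldt zeta function, we obtain
\[
\ell(\mathbf E)=(-t)^at^{2s}\,\mathcal G\,\Theta/\cL^\Sigma\qquad\text{with }\mathcal G\in\Frac(\II\widehat\otimes\JJ).
\]
Here $\mathcal G\ne0$, since $L^\Sigma(V_\kappa\otimes\lambda(s-1))$ is an absolutely convergent Euler product.

As $\fZ\cap A=0$, the element $\mathcal G$ is a unit at $\fZ$, and $c$ is not constant on $\fZ$. By Proposition~\ref{prop:theta}(ii), $\Theta$ is also a unit at $\fZ$. If $m>0$, then $\mathbf E-\mathbf F\in\cS\otimes\Frac R'$ therefore has a pole of some order $m'\ge m$ at $\fZ$. Thus $z^{m'}(\mathbf E-\mathbf F)$ is a primitive vector of $\cS_\fZ$ which is a $\theta$-eigenvector modulo $z^{m'}$.
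\end{proof}

\section{Iwasawa theory}

\subsection{Selmer complexes and Selmer groups}
Put $\TT=T_f\otimes\LL(\Psi^{-1})$. Let $C$ be its Selmer complex \cite{Ne}, with the condition $F^+$ at $\fp$ and $\fp^c$ and unramified conditions elsewhere. Let $C^\Sigma$ and $C_+$ be obtained by dropping the conditions at $\Sigma$ and at $\fp$, respectively. Let $\mathbf C$ and $\mathbf C^\Sigma$ be the analogous complexes for $\mathbf V\otimes\Psi^{-1}$ over $R\otimes_\II\II_\wp$. Cohomology over a localised ring means localised continuous cohomology. We use the following standard consequences of \cite[Chapters~6--9]{Ne}.

\begin{itemize}
\item[(S1)] Since $V_f|_{G_K}$ is absolutely irreducible, each of $C\otimes L$, $C^\Sigma\otimes L$, $\mathbf C$, $\mathbf C^\Sigma$ is locally given by a square matrix in degrees $1$ and $2$. We write $\fF$, $\fF^\Sigma$, $\cF$, $\cF^\Sigma$ for the determinants. For $C_+\otimes L$ the matrix has one more column than rows.

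\item[(S2)] $\mathbf C^\Sigma$ specialises to $C^\Sigma\otimes L$ at $\wp$. Dropping the condition at $v\nmid p$ multiplies the determinant by that of $\Frob_v-1$ on $H^1(I_v,-)$, which is the Euler polynomial of the Tate dual. So $\fF^\Sigma$ and $\fL^\Sigma:=\cL^\Sigma\bmod\wp$ are obtained from $\fF$ and $\fL$ by multiplying by the same non-zero element, up to units. The same holds for $\cF^\Sigma$ and $\cL^\Sigma$ over $R\otimes_\II\Frac\II$.

\item[(S3)] Complex conjugation carries the Tate dual of $\mathbf V\otimes\Psi^{-1}$ to its twist by $*$. By global duality, $\cF^*$ and $\cF$ have the same divisor over $R\otimes_\II\Frac\II$.

\item[(S4)] $\fF$ generates $\Char(\fX(f\otimes\alpha/K_\infty))\otimes L$. After inverting $p$, the complex $C/S$ has as $H^1$ the compact Greenberg Selmer group over $D_\infty$, and as $H^2$ the module $\fX(f\otimes\alpha/D_\infty)$. The local error terms in this comparison vanish because, for reasons of weight, no anticyclotomic twist of $F^-V_f$ is trivial at a prime above $p$.
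\end{itemize}

\subsection{Lower bounds from Eisenstein congruences}

\begin{theorem}\label{thm:lower}
If $\fZ$ is a height one prime of $R$ with $\fZ\cap A=0$, then $\ord_\fZ\cL\le\ord_\fZ\cF$.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:fe}(i) and (S3) we may replace $\fZ$ by $\fZ^*$. Any two of $a,b,a^*,b^*$ have independent linear parts, so we may assume that neither $a$ nor $b$ is constant on $\fZ$. If $x^{a^*}$ or $x^{b^*}$ is trivial modulo $\fZ$, then $\ord_\fZ\cL=0$ by Lemma~\ref{lem:fe}, so we exclude this too. The quotients $\delta_i/\delta_j$ for $i<j$ have the exponents
\[
a+1,\quad b+1,\quad 2s-1,\quad \kappa-1,\quad a^*,\quad b^*.
\]
Hence \emph{the four characters $\delta_i$ are distinct modulo $\fZ$}, at both primes above $p$. Replace $\fZ$ by a prime of $R'$ above it, and let $z$ and $m$ be as in Proposition~\ref{prop:cong}. By (S2) we must show that $\ord_\fZ\cF^\Sigma\ge m$. We may assume $m>0$.

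The representations of Theorem~\ref{thm:SU}(ii) interpolate to a continuous pseudocharacter $\mathsf t\colon G_K\to\bh$. The algebra $\cA_0=\bh[G_K]/\ker\mathsf t$ is finite over $R'$, and $G_K\to\cA_0^\times$ is continuous. By density of the classical points, for $\fq\mid p$ and all $g_i\in I_\fq$ we have in $\cA_0$
\begin{equation}\label{eq:ord}
(g_1-\delta_1(g_1))(g_2-\delta_2(g_2))(g_3-\delta_3(g_3))(g_4-\delta_4(g_4))=0 .
\end{equation}

Let $\hat\bh$ be the local factor of $\bh\otimes\hat R'_\fZ$ given by Proposition~\ref{prop:cong}, and $I$ the kernel of $\hat\bh\to R'_\fZ/z^m$. The ring $\hat\bh$ is reduced. Modulo $I$, the pseudocharacter $\mathsf t$ is the trace of $r_1\oplus r_2\oplus r_3$, where
\[
r_1=\Psi,\qquad r_2=\mathbf V,\qquad r_3=\Psi\eps^{1-2s}.
\]
These are absolutely irreducible and distinct modulo $\fZ$. By \cite[Theorems~1.4.4 and~1.5.5, Proposition~1.5.1]{BC}, $\cA_0\otimes_{\bh}\hat\bh$ is a generalised matrix algebra, given by finitely generated fractional ideals $\cA_{ij}$ of $\hat\bh$ with $\cA_{ij}\cA_{ji}\subset I$ for $i\ne j$. Moreover, for $\{i,j\}=\{2,3\}$ there is an injection
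\begin{equation}\label{eq:ext}
\Hom_{\hat\bh}(\cA_{i1}/\cA_{ij}\cA_{j1},R'_\fZ/z^m)\hookrightarrow H^1(G_{K,\Sigma p},(r_i\otimes\Psi^{-1})/z^m),
\end{equation}
and the extensions in its image are $\cA_0$-modules.

Let $Y$ be such an extension, restricted to $I_\fq$; if $i=2$, divide it by $F^+\mathbf V$. Then $Y$ is an extension of $\delta_2$ by $\delta_3$ or by $\delta_4$. Choose $g_1,g_3,g_4$ so that $g_1-\delta_1(g_1)$ is invertible on $Y$ and the last two factors of \eqref{eq:ord} are invertible on $\delta_2$. By \eqref{eq:ord}, the image of those two factors in $Y$ is a $\delta_2$-eigenspace, and it maps onto the quotient $\delta_2$. So $Y$ splits. The coefficient characters are ramified modulo $\fZ$, so $Y$ also splits over $K_\fq$.

For $i=3$, the classes \eqref{eq:ext} thus lie in the cohomology of $\eps^{1-2s}$ and vanish above $p$. The residue field of $\fZ$ contains $\Frac\LL_\cyc$. Over this field the local cohomology at $\Sigma$ is zero, and there are no everywhere locally trivial classes, by the weak Leopoldt theorem for the cyclotomic tower. Nakayama's lemma gives
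\[
\cA_{31}=\cA_{32}\cA_{21},\qquad\text{and so}\qquad\cA_{23}\cA_{31}\subset I\cA_{21}.
\]

We next show that $\cA_{21}$ is a faithful $\hat\bh$-module. Otherwise it vanishes on some irreducible component, and then so does $\cA_{31}$. On that component $\mathsf t$ has a one-dimensional constituent $\psi$ congruent to $\Psi$. It factors through $\cA_0$, so it is continuous. By \eqref{eq:ord}, $\psi=\delta_2$ on $I_\fq$ for both $\fq\mid p$. By class field theory $\psi/\Psi$ has finite order, and since the residue characteristic is zero, $\psi=\Psi$. Thus $\Psi(g)$ is a root of the characteristic polynomial of $g$ on a whole component of $\bh$. This contradicts \eqref{eq:unitary}.

The Fitting ideal of $\cA_{21}$ is therefore zero, so $\cA_{21}/I\cA_{21}$ has length at least $m$. For $i=2$, the image of \eqref{eq:ext} then has length at least $m$, and it satisfies the Greenberg conditions at $p$. So $H^1(\mathbf C^\Sigma\otimes R'_\fZ/z^m)$ has length at least $m$. By (S1), $\ord_\fZ\cF^\Sigma\geq m$.
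\end{proof}

\begin{corollary}\label{cor:lower}
Suppose that $\fL\ne0$. If $\fP$ is a height one prime of $\LL$ with $\fP\cap\LL_\cyc=0$, then $\ord_\fP\fL\le\ord_\fP\fF$.
\end{corollary}

\begin{proof}
Localise $R$ at the preimage of $\fP$, which meets $A$ in $\wp A$. The result is a regular local ring. Its height one primes other than $\wp R$ meet $A$ trivially, and $\cL^\Sigma$ is a unit at $\wp R$. By Theorem~\ref{thm:lower} and (S2), $\cL^\Sigma$ divides $\cF^\Sigma$ in this ring. Reduce modulo $\wp$ and use (S2) again.
\end{proof}

\subsection{Upper bounds from Beilinson--Flach elements}
Put $M=\Ind_K^\QQ\TT$ and $\TT_m=\TT\otimes\ZZ_p[\Gal(\QQ(\mu_m)/\QQ)]$.

\begin{theorem}[Kings--Loeffler--Zerbes]\label{thm:KLZ}
There is a non-zero $\mathfrak d\in\LL_\ac$ and, for all square-free $m$ prime to a fixed integer, there are classes $\BF_m\in H^1(K,\TT_m)$ and $z_m\in H^1(K_\fp,F^-\TT_m)$, with the following properties.
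\begin{itemize}
\item[(a)] $\BF_m$ is unramified away from $mp$. Its image in the cohomology of $F^-\TT_m$ is $0$ at $\fp^c$ and $\mathfrak d z_m$ at $\fp$.
\item[(b)] Corestriction sends $\BF_m$ and $z_m$ to $\prod_{q\mid m}Q_q$ times $\BF_1$ and $z_1$. Modulo $q-1$, the element $Q_q\in\LL$ is a unit multiple of $\det(1-\Frob_q\mid M)$.
\item[(c)] The Coleman map $H^1(K_\fp,F^-\TT)\to\LL\otimes L$ sends $z_1$ to $\fL$, and is an isomorphism at each height one prime not containing $p$.
\item[(d)] There is a linear form on $H^1(C_+)$, with values in $\LL\otimes_{\LL_\ac}\Frac\LL_\ac$, which sends $\BF_1$ to the second $p$-adic $L$-function of Hida. For one choice of sign, this function interpolates non-zero multiples of $L(V_f\otimes\chi)$ for $\chi\in\chi_0\xi^\ZZ$ with $\pm l\ge k/2$.
\end{itemize}
\end{theorem}

This is \cite[\S8.1, Theorems~8.2.8 and~10.2.2]{KLZ} for $f$ and the CM family $\mathbf g$ over $\LL_\ac$ whose cyclotomic twists are induced from $\Psi$. The Galois module $M(\mathbf g)^*$ need not be induced, but it becomes so over $\Frac\LL_\ac$. We push the classes forward along any map to the induced lattice which is generically an isomorphism. By Ohta's theorem, $F^+M(\mathbf g)^*$ is free of rank one over the cuspidal Hecke algebra. The element $\mathfrak d$ is the index of its image, and $z_m$ is the local class before pushing forward. We choose the auxiliary integer of \cite{KLZ} to be $1$ modulo $p$ and to have $\eta$-value $-1$, which makes its factor a unit.

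\begin{theorem}\label{thm:upper}
Let $\fP$ be a height one prime of $\LL$ not containing $p$.

\textup{(i)} We have $\ord_\fP\fF\le\ord_\fP\fL$.

\textup{(ii)} If $\fP=(S)$ and $\BF_1\notin S\,H^1(C_+)_\fP$, then $H^2(C_+)_\fP=0$ and $\BF_1$ is a basis of $H^1(C_+)_\fP$.
\end{theorem}

\begin{proof}
Let $\bar\LL=\LL/\fP$ and $\bk=\Frac\bar\LL$. Suppose first that $\Psi\equiv\Psi^c\bmod\fP$. Then $M\otimes\bar\LL$ is the sum of the cyclotomic deformations of two Dirichlet twists of $T_f$. Their Selmer groups are cotorsion by Kato \cite[Theorem~17.4]{Ka}, so $\ord_\fP\fF=0$.

Now assume $\Psi\not\equiv\Psi^c$. As $f$ is not a CM form, $M_\bk$ and its Tate dual $M_\bk^\dagger$ are absolutely irreducible. They are isomorphic only if $\fP=(S)$, and the self-duality is then alternating. By Shapiro's lemma we regard all Selmer complexes as complexes for $M$ over $\QQ$.

Call $\sigma\in G_{\QQ,\Sigma p}$ \emph{admissible} if $\eps(\sigma)=1$ and $\sigma-1$ is invertible on $M_\bk$. Such elements exist, because the commutator subgroup of $G_K$ does not act unipotently on $V_f$.

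\smallskip\noindent\emph{Step 1: deforming the Selmer complexes.}
Let $\sigma_1,\dots,\sigma_r$ be admissible. For each $n$, choose distinct primes $q_{i,n}\equiv1\bmod p^n$ with Frobenius elements converging to $\sigma_i$ as $n\to\infty$. Let $\nu_{i,n}\colon G_\QQ\to\ZZ/p^n$ be the $p^n$-th power residue character modulo $q_{i,n}$, formed with a fixed basis of $\ZZ_p(1)$. These characters deform $\TT$ over $\LL[(\ZZ/p^n)^r]$, which is a quotient of $\LL_\infty=\LL[[u_1,\dots,u_r]]$. Form the exact triangle
\[
C_n\longrightarrow C_{+,n}\longrightarrow C_{\fp,n}
\]
for this deformation, with no local conditions at the primes $q_{i,n}$. Here $C_{\fp,n}$ computes the cohomology of $F^-$ at $\fp$. By Theorem~\ref{thm:KLZ}(a), we have a class in $H^1(C_{+,n})$ whose image is $\mathfrak d$ times a class in $H^1(C_{\fp,n})$.

These complexes are perfect, and the ranks of their minimal models are bounded independently of $n$. By compactness of $\LL_\infty$, we may pass to a subsequence along which the matrices of the differentials and maps, and the coordinates of the cocycles, converge. We obtain a triangle $C_\infty\to C_{+,\infty}\to C_{\fp,\infty}$ over $\LL_\infty$, and classes with $\BF_\infty\mapsto\mathfrak d z_\infty$.

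Let $B$ be the localisation of $\LL_\infty$ at $(\fP,u_1,\dots,u_r)$. It is a regular local ring with residue field $\bk$. At $u=0$, dropping the conditions at the auxiliary primes contributes in the limit the complexes $\sigma_i-1\colon M\to M$, which are acyclic at $\fP$. So over $B/(u)=\LL_\fP$ we recover the complexes $C$ and $C_+$. By Theorem~\ref{thm:KLZ}(b), the classes $\BF_\infty$ and $z_\infty$ become unit multiples of $\BF_1$ and $z_1$.

\smallskip\noindent\emph{Step 2: the first order terms.}
Let $H$ be $H^1$ of $C\otimes\bk$ or of $C_+\otimes\bk$. Let $H^\dagger$ be $H^1$ of the dual Selmer complex, which is dual to the corresponding $H^2$. The decomposition groups above $p$ are open in $\Gamma$, so the local groups $H^0$ at $p$ vanish over $\bk$. Hence $H$ and $H^\dagger$ are subspaces of the cohomology of $G_{\QQ,\Sigma p}$.

In a minimal model over $B/\fP B$, the linear part of the differential is $\sum_iu_i\partial_i$. Here $\partial_i$ is the Bockstein map in the direction $u_i$, viewed as a bilinear form on $H\times H^\dagger$. Up to a fixed sign, $\partial_i(x,y)$ is the limit of the invariants of $\nu_{i,n}\cup x\cup y$.

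We compute this limit. After scaling, $x$ and $y$ are cocycles over $\bar\LL$, and $y(\sigma_j)=(\sigma_j-1)y_j$ with $y_j$ integral. The local conditions give cochains $\vartheta_v$, for $v\in\Sigma\cup\{p\}$, which bound $x\cup y$ locally. Since $H^2(G_{\QQ,\Sigma p},\bar\LL(1))$ injects into the local groups, $x\cup y=d\vartheta$ for a global cochain $\vartheta$. At $v=q_{j,n}$, the cochain $\vartheta_v=-x\cup y_j$ bounds $x\cup y$, with an error tending to zero. The invariant is the sum over all these $v$ of the local pairings of $\nu_{i,n}$ with the Kummer classes $\vartheta-\vartheta_v$. Up to fixed signs, the terms are as follows.
\begin{itemize}
\item At $q_{j,n}$ with $j\ne i$, both classes are unramified and the term is zero.
\item At $q_{i,n}$, the term tends to $\vartheta(\sigma_i)+\langle x(\sigma_i),\sigma_iy_i\rangle$.
\item At $v\in\Sigma\cup\{p\}$, the term is $\ord_v(\vartheta-\vartheta_v)\,\nu_{i,n}(v)$, and $\nu_{i,n}(v)$ tends to the value at $\sigma_i$ of the Kummer cocycle of $v$.
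\end{itemize}
In particular $\partial_i=\partial_{\sigma_i}$ depends only on $\sigma_i$.

Let $G_0$ be the subgroup acting trivially on $M$ and $\mu_{p^\infty}$, and let $g,g'\in G_0$. The commutator $[g,g']$ is killed by $x$, by $y$ and by all Kummer cocycles. Replacing $\sigma$ by $[g,g']\sigma$ therefore changes only the term $\vartheta(\sigma)$, and $d\vartheta=x\cup y$ gives
\begin{equation}\label{eq:comm}
(\partial_{[g,g']\sigma}-\partial_\sigma)(x,y)=\pm\bigl(\langle x(g),y(g')\rangle-\langle x(g'),y(g)\rangle\bigr).
\end{equation}

\smallskip\noindent\emph{Step 3: the choice of the $\sigma_i$.}
The group $G_{K,\Sigma p}/G_0$ has reductive Lie algebra. Its centre has open image in $\Gamma$ and acts on $V_f$ by scalars in $L$. Since $\bar\LL$ is not finite over $\fo$, some central element acts on $V_f\otimes\bk(\Psi^{\pm1})$ by a scalar different from $1$. By Sah's lemma, restriction to $G_0$ is injective on the first cohomology of $M_\bk$ and of $M_\bk^\dagger$.

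Suppose $\fP\ne(S)$. Evaluation of cocycles maps $G_0$ to $\Hom(H,M_\bk)\oplus\Hom(H^\dagger,M_\bk^\dagger)$. The span of the image is a subrepresentation, and it is the whole space by irreducibility and the injectivity just proved. By \eqref{eq:comm}, the forms $\partial_\sigma$ span all bilinear forms on $H\times H^\dagger$.

Suppose $\fP=(S)$, and identify $M_\bk^\dagger$ with $M_\bk$. Then $H^\dagger=H$ for $C$, while $H^\dagger$ is a hyperplane of $H$ for $C_+$. The image of $G_0$ spans $\Hom(H,M_\bk)$, and $\langle\,,\rangle$ is alternating. By \eqref{eq:comm}, the span of the $\partial_\sigma$ contains the restrictions of all symmetric forms on $H$.

Choose $\sigma_1,\dots,\sigma_r$ so that the $\partial_i$ span these spaces, for both $C$ and $C_+$. A generic square matrix, symmetric or not, has irreducible determinant if it is non-empty. After a generic column is added, the maximal minors have no common factor. Taking initial forms modulo $\fP$, we conclude that over $B$:
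\begin{itemize}
\item the determinant $\fF_\infty$ of $C_\infty$ is not in $\fP B$;
\item the maximal minors of the minimal model of $C_{+,\infty}$ have no common factor, so $H^2(C_{+,\infty})$ is pseudo-null.
\end{itemize}

\smallskip\noindent\emph{Step 4: conclusion.}
Over $B$, the complex $C_{\fp,\infty}$ is free of rank one in degree $1$, since this holds over $\bk$. So we may view $z_\infty$ as an element of $B$. The triangle gives a map $B/(\mathfrak d z_\infty)\to H^2(C_\infty)$ with pseudo-null cokernel. Hence $\fF_\infty$ divides $\mathfrak d z_\infty$. In $B$, the element $\mathfrak d$ is a unit times a power of a generator of $\fP$, so $\fF_\infty$ divides $z_\infty$. Setting $u=0$ and applying Theorem~\ref{thm:KLZ}(c) proves (i).

As the maximal minors are coprime, their signed vector generates $H^1(C_{+,\infty})$ over $B$. So $\BF_1$ is a multiple of the vector of minors of the minimal model of $(C_+)_\fP$. If $H^2(C_+)_\fP\neq0$, all these minors lie in $\fP$, and then $\BF_1\in\fP\,H^1(C_+)_\fP$. This proves (ii).
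\end{proof}

\subsection{The two-variable identity and the $\LL_\ac$-adic height pairing}

\begin{proposition}\label{prop:S}
We have $\ord_S\fF=\ord_S\fL$, where infinite orders are allowed. The rank of $\fX(f\otimes\alpha/D_\infty)$ is $0$ if $\epsilon(f/K)=+1$, and is $1$ if $\epsilon(f/K)=-1$.
\end{proposition}

\begin{proof}
If $\epsilon(f/K)=+1$, then $\ord_S\fL=0$ by Corollary~\ref{cor:nv}. So $C_{(S)}$ is acyclic by Theorem~\ref{thm:upper}(i).

Suppose $\epsilon(f/K)=-1$. Non-zero elements of $\LL_\ac$ are units at $(S)$. By Proposition~\ref{prop:nv}(ii) and Theorem~\ref{thm:KLZ}(d), a linear form $H^1(C_+)_{(S)}\to\LL_{(S)}$ sends $\BF_1$ to a unit. So Theorem~\ref{thm:upper}(ii) applies. With parts (a) and (c) of Theorem~\ref{thm:KLZ}, it shows that $C_{(S)}$ is the complex $\fL\colon\LL_{(S)}\to\LL_{(S)}$. Finally $S$ divides $\fL$ by Corollary~\ref{cor:nv}, so the rank is one by (S4).
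\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
If $\fL=0$, then $\fF=0$ by Proposition~\ref{prop:S}, and we take $h=1$. Otherwise $\fL/\fF\in\LL\otimes L$ by Theorem~\ref{thm:upper}(i). By Corollary~\ref{cor:lower}, each prime factor of $\fL/\fF$ meets $\LL_\cyc$ non-trivially, and so is generated by an element of $\LL_\cyc$. By Proposition~\ref{prop:S}, none of them is $(S)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The ranks are given by Proposition~\ref{prop:S}, and the vanishing of $\fL_{f,0}^{(\alpha)}$ by Corollary~\ref{cor:nv}. Let $\mathfrak Q\not\ni p$ be a height one prime of $\LL_\ac$, and let $B$ be the localisation of $\LL$ at $(\mathfrak Q,S)$. The element $h$ is a unit of $B$, so $\fL B=\fF B$. Represent $C\otimes B$ by a square matrix whose reduction to the discrete valuation ring $B/S$ is diagonal. By (S4), the product $\Delta$ of the non-zero diagonal entries of this reduction generates the characteristic ideal of $\fX(f\otimes\alpha/D_\infty)_{\mathrm{tor}}$ at $\mathfrak Q$.

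In case (i) no diagonal entry vanishes. So $\fF\equiv\Delta\bmod S$, as required.

In case (ii) exactly one diagonal entry vanishes modulo $S$. Write it as $S\beta$, so that $\fF\equiv S\beta\Delta\bmod S^2$. The class of $\beta$ in $B/S$ is the matrix of the cyclotomic Bockstein map
\[
H^1(C\otimes B/S)\longrightarrow H^2(C\otimes B/S)/\mathrm{torsion}.
\]
Global duality identifies the target with the linear dual of the Selmer group of the Tate dual. The resulting pairing is the $\LL_\ac$-adic height pairing, up to a non-zero constant \cite[\S\S11.1, 11.3]{Ne}. So $\beta$ generates $\mathfrak{Reg}_\ac$ at $\mathfrak Q$, while $\beta\Delta$ generates the same ideal as $\fL_{f,1}^{(\alpha)}$. This holds for every $\mathfrak Q$, which proves the theorem.
\end{proof}

\end{document}
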